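# Virtual lifting of mod ℓ representations of reductive p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every modular representation of a finite group is the reduction of a virtual representation in characteristic zero. We settle the corresponding question for reductive p-adic groups and primes ℓ ≠ p. The statement is false in general: we give a split semisimple counterexample for every ℓ. It becomes true, for every group and every ℓ ≠ p, after multiplication by a bounded power of the order of the Weyl group.

## 1. Introduction

Let $F$ be a non-archimedean local field, of any characteristic, with residue field $\mathbb F_q$ of characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive group, and $W$ its relative Weyl group. Fix a prime $\ell\ne p$ and put $K=\overline{\mathbb Q}_\ell$, $k=\overline{\mathbb F}_\ell$.

For $C=K$ or $k$, let $R_C(G)$ be the Grothendieck group of smooth $C$-representations of finite length. Let $R_K^{\rm int}(G)$ be the subgroup generated by the integral ones. Reduction of lattices defines
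$$r_\ell:R_K^{\rm int}(G)\longrightarrow R_k(G).$$
For finite groups this map is surjective, by Brauer's theorem. Henniart and Vignéras record the p-adic case as open: "it is not known in general if virtual finite length $\mathbb F_\ell^{ac}$-representations lift to characteristic 0" [HV, Introduction].

**Previous results.**

- The map $r_\ell$ is surjective for $\mathrm{GL}_n(F)$ (Dat [Da2]) and for its inner forms (Mínguez–Sécherre [MS1, Théorème 9.40]).
- Every irreducible representation of $\mathrm{SL}_2(F)$ lifts [HV].
- For banal $\ell$, irreducible cuspidal representations of any $G$ lift (Dat–Helm–Kurinczuk–Moss [DHKM2, Proposition 4.15]). Droschl [Dr] treats banal representations of classical groups.

**New results.** The first has no restriction on $G$, $F$ or $\ell\neq p$.

**Theorem A.** *There is a positive integer $n$, dividing a power of $|W|$ and depending only on the relative root system of $G$, such that $n\,R_k(G)\subset \operatorname{im} r_\ell$.*

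**Theorem B.** *Let $\ell$ be any prime. Suppose $q\equiv1 \pmod \ell$, and $q\equiv 1\pmod 4$ if $\ell=2$. There is a central subgroup $\mu\subset \mathrm{SL}_\ell^{\ell+1}$ such that, for $G=(\mathrm{SL}_\ell^{\ell+1}/\mu)(F)$, the cokernel of $r_\ell$ has a quotient of order $\ell$.*

For example, $r_2$ is not surjective for $\mathrm{SL}_2^3/\mu_2$ over $\mathbb Q_5$, with $\mu_2$ embedded diagonally. We do not compute the cokernel in general. In particular, we do not decide whether it vanishes when $\ell\nmid|W|$.

**Method.** Mínguez and Sécherre [MS2], building on [Da2], proved that the Jacquet–Langlands correspondence preserves congruences. They discard parabolically induced representations and use Brauer characters to carry what remains to an inner form that is compact modulo the centre.

We apply this idea to lifting. A general $G$ has no such inner form, so we use instead the stabilizers of the facets of its building. There Brauer's theorem supplies lifts, and the Euler–Poincaré pairing brings them back to $G$.

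This requires two new facts about Brauer characters. They compute the ranks of idempotents of the Hecke algebra (Theorem 3.2), and they determine a representation modulo rational combinations of induced ones (Corollary 4.2). Related results for $k$-valued traces, which see multiplicities only modulo $\ell$, are due to Ciubotaru–He [CH] and He [He].

## 2. Preliminaries

### 2.1. Notation

Fix an isomorphism $K\simeq\mathbb C$, hence a square root of $q$. Let $\mathcal O\subset K$ be the ring of integers of the maximal unramified extension of $\mathbb Q_\ell$, and $[\,\cdot\,]:k\to\mathcal O$ the Teichmüller map.

For a Levi subgroup $M$, let $A_M$ be its split centre. Put $Z=X_*(A_G)(\varpi)$, with $\varpi$ a uniformizer, and $\Gamma=G/Z$. Every irreducible representation of $G$ is an unramified twist of one of $\Gamma$. We use the same letters for parabolic and Levi subgroups of $G$ and their images in $\Gamma$.

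Write $R_C=R_C(\Gamma)$. Let $I_C\subset R_C$ be generated by the representations induced from proper parabolic subgroups. For $P=MN_P$, let $V_P$ be the unnormalized Jacquet module. For standard $P$, let $i_M,r_M$ be the normalized functors, and put $T_M=i_Mr_M$.

For a $\mathbb Z[1/p]$-algebra $R$, let $\mathcal H_R$ be the algebra of locally constant, compactly supported $R$-valued measures on $\Gamma$. An open pro-$p$ subgroup $U$ gives an idempotent $e_U$. We write $\Theta_V$ for the trace on $V$.

Let $\Gamma_c$ be the set of compact elements. Let $\Gamma_{\ell'}\subset\Gamma_c$ be the set of *$\ell$-regular* elements, those of pro-order prime to $\ell$. Both sets are open, closed and conjugation-invariant. The space $\mathcal H_R^c$ of measures supported on $\Gamma_c$ is spanned by the $ge_U$ with $g$ compact and normalizing $U$.

Every compact subgroup stabilizes a facet of the building. Hence there is an integer $b$ with $g^{\ell^b}\in\Gamma_{\ell'}$ for all $g\in\Gamma_c$. We have:

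**(2.1)** *The complement of $\Gamma_{\ell'}$ is a disjoint union of open and closed invariant sets, each of which contains no $\ell^j$-th power once $j$ is large enough.*

Indeed, let $\lambda(g)$ be the largest absolute value of the valuation of an eigenvalue of $\mathrm{Ad}(g)$. This is a locally constant class function with values in $\frac1{(\dim G)!}\mathbb Z$. It vanishes exactly on $\Gamma_c$, and $\lambda(g^n)=n\lambda(g)$ for $n\ge1$. Take the sets $\Gamma_c\setminus\Gamma_{\ell'}$ and $\lambda^{-1}(t)$ for $t>0$.

Let $V$ be a $k$-representation of finite length. Its *Brauer character* $B_V$ ([Da2], [Ts]) is the following distribution. On a compact open subgroup of pro-order prime to $\ell$, it is the character of the unique lift of $V$. Outside $\Gamma_{\ell'}$ we set it equal to zero. It is an $\mathcal O$-valued trace on $\mathcal H_{\mathcal O}$, and
$$B_{r_\ell\sigma}=1_{\Gamma_{\ell'}}\Theta_\sigma .$$
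For $x\in R_k\otimes K$, we have $B_x=0$ if and only if $x^U=0$ in $R_k(J/U)\otimes K$ for every compact open $J$ and every open normal pro-$p$ subgroup $U$ of $J$. These are linear conditions with integer coefficients.

### 2.2. Quoted results

We use the basic theory in [Vi] and the following results. The Euler–Poincaré pairing is recalled in §5.

**(Q1)** Second adjointness holds over every $\mathbb Z[1/p]$-algebra, and Jacquet functors preserve admissibility over noetherian ones [DHKM1, Corollaries 1.3 and 1.5]. In particular, $T_M$ preserves integrality and commutes with $r_\ell$.

**(Q2)** Given finitely many irreducible $k$-representations, the centre of the category of smooth $\mathcal O[\Gamma]$-modules contains an idempotent that acts as $1$ on them and as $0$ on all but finitely many Bernstein components over $K$. This follows from the decomposition by depth [Da1, Appendix A].

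**(Q3)** There are $c_M\in\mathbb Z[1/|W|]$, depending only on the relative root system, such that
$$\mathcal A=1+\sum_{M\ne G}c_MT_M$$
kills all properly induced $K$-representations of $G$ [BDK, §5]. Thus $\mathcal A$ is a projector on $R_K\otimes K$ with kernel $I_K\otimes K$. It preserves Bernstein components. Each component contains only finitely many irreducible representations of $\Gamma$ outside $I_K\otimes K$ [BDK, §3]. We let $c$ be the least common denominator of the $c_M$.

**(Q4)** If $f\in\mathcal H_K$ and $\Theta_\sigma(f)=0$ for all $\sigma\in R_K$, then $f$ is a sum of commutators ([Ka]; in any characteristic, [HL, Part II]). The references treat $G$. To pass to $\Gamma$, twist by characters to assume that $f$ is supported on one coset of the subgroup $G^1$ generated by the compact subgroups of $G$. Then lift $f$ to one coset of $G^1$ in $G$.

### 2.3. Jacquet modules

Put $\mathfrak a_M=(X_*(A_M)/X_*(A_G))\otimes\mathbb Q$, and let $H_M:M\to\mathfrak a_M$ be the usual homomorphism.

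Suppose $g\in M$ is compact modulo $A_M$ and strictly contracts $N_P$. There is a point $y$ in the image of the extended building of $M$ which $g$ translates along $\mathfrak a_M$. We call the Moy–Prasad groups $U=G_{y,r}$, $r>0$, *adapted to $g$*. They have Iwahori decompositions $U^-U_MU^+$ with
$$gU^+g^{-1}\subset U^+,\qquad gU_Mg^{-1}=U_M,\qquad g^{-1}U^-g\subset U^- .$$
The element $T=e_Uge_U$ satisfies $T^n=e_Ug^ne_U$. By Jacquet's lemma, for every smooth module $V$,
$$V^U[T^{-1}]\xrightarrow{\ \sim\ }(V_P)^{U_M},\quad\text{with $T$ acting as $g$.}\tag{2.2}$$

By Deligne [De], every noncompact $g\in\Gamma$ has this form for a proper $P$, which is standard after conjugation. We choose the sign of $H_M$ so that $\nu=H_M(g)$ is then dominant. The vector $\nu$ is nonzero and determines $P$.

**Lemma 2.1.** *Let $U=G_{y,r}$, with $r>0$ and $y$ in the image of the extended building of $M$. There is an idempotent $e\in e_U\mathcal H_{\mathcal O}e_U$, commuting with the stabilizer of $y$ in $M$, such that $eV\to(V_P)^{U_M}$ is bijective for every smooth $\mathcal O[\Gamma]$-module $V$.*

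*Proof.* This is Bernstein's stabilization theorem; we deduce it from (Q1). Take a strictly contracting $a\in A_M$ and put $T=e_Uae_U$.

The module $\mathcal P=\mathcal H_{\mathcal O}e_U$ represents $V\mapsto V^U$. By second adjointness, some module $\mathcal Q$ represents $V\mapsto(V_P)^{U_M}$. The projection corresponds to a map $j:\mathcal Q\to\mathcal P$. This map intertwines the automorphism $a$ of $\mathcal Q$ with right multiplication by $T$.

By (2.2) for $V=\mathcal Q$, a power of $a$ factors through $j$, so $j$ is injective. By (2.2) for $V=\mathcal P/j\mathcal Q$, we have $\mathcal PT^n\subset j\mathcal Q$ for some $n$. Hence $j\mathcal Q=\mathcal PT^n$ and $\mathcal P=j\mathcal Q\oplus\ker T^n$. Let $e$ be the projector onto $j\mathcal Q$. It commutes with every endomorphism that commutes with $T$. ∎

For a representation $\rho$ of $M$ and an open pro-$p$ subgroup $U$, Mackey's formula gives
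$$(i_M\rho)^U\simeq\bigoplus_{x\in P\backslash\Gamma/U}\rho^{U_x},\tag{2.3}$$
where $U_x$ is the image of $P\cap xUx^{-1}$ in $M$.

**Lemma 2.2.** *Let $(R,C)=(k,k)$ or $(\overline{\mathbb Z}_\ell,K)$, and $h\in\mathcal H_R$. There is a matrix $h_M\in \mathrm{Mat}_d(\mathcal H_R)$ such that, for every $C$-representation $V$ of finite length, $h$ on $T_MV$ and $h_M$ on $V^d$ have the same nonzero eigenvalues, with multiplicities.*

*Proof.* Let $h$ be $U$-bi-invariant. By (2.3) and Lemma 2.1, the functor $V\mapsto(T_MV)^U$ on smooth $R[\Gamma]$-modules is a direct summand of some functor $V\mapsto(V^{U'})^d$. Extend the action of $h$ by zero and apply Yoneda's lemma. ∎

## 3. Brauer characters of idempotents

The argument of this section develops the classical count of cyclic words used for idempotents of group rings; see [Ba].

For a finite rank operator over $k$, let $\tau$ be the sum of the Teichmüller lifts of its eigenvalues. Write $\tau_V(h)$ for its value on $h$ acting on $V$.

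If $X$ is a square matrix over $\mathcal O$ with reduction $\bar X$, then
$$\operatorname{tr}X^{\ell^n}\equiv\tau(\bar X^{\ell^n})\pmod{\ell^{n+1}}.\tag{3.1}$$
To see this, expand $\operatorname{tr}(X+\ell E)^{\ell^n}$ in words. A word containing $E$ whose rotation stabilizer has order $\ell^i$ contains $E$ at least $\ell^i$ times. Its orbit therefore contributes a multiple of $\ell^{n-i+\ell^i}$, hence of $\ell^{n+1}$. So the left side of (3.1) depends only on $\bar X$ modulo $\ell^{n+1}$. Now use a triangularizable lift with Teichmüller eigenvalues.

A *decomposition* of $h$ is a finite sum $h=\sum h_\alpha$, together with nonempty compact sets $S_\alpha\supset\operatorname{supp}h_\alpha$. For a word $w=\alpha_1\cdots\alpha_m$, put
$$h_w=h_{\alpha_1}\cdots h_{\alpha_m},\qquad S_w=S_{\alpha_1}\cdots S_{\alpha_m}.$$
Fix $N=\ell^n$. A decomposition is *fine* for an open cover of $\Gamma$ if every $S_w$ with $|w|\le N$ lies in a member of the cover. By compactness, the decomposition along the cosets $gU$ of a sufficiently small $U$ is fine.

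**Lemma 3.1.** *Let $h=\sum h_\alpha$ over $k$. Choose $U'$ such that the $h_\alpha$ are $U'$-bi-invariant, and lift their matrices on $V^{U'}$ to matrices $X_\alpha$ over $\mathcal O$. For every rotation-stable set $\mathcal S$ of words of length $N$,*
$$\sum_{w\in\mathcal S}\operatorname{tr}X_w\equiv\sum_{w\in\mathcal S}\tau_V(h_w)\pmod{\ell^{n+1}}.$$
*In particular, $\tau_V(h^N)\equiv\sum_{|w|=N}\tau_V(h_w)$. The same holds for matrices over $\mathcal H_k$.*

*Proof.* Both summands are invariant under rotation. If the orbit of $w$ has $\ell^{n-i}$ elements, then $w=v^{\ell^i}$, and the summands agree modulo $\ell^{i+1}$ by (3.1). ∎

**Theorem 3.2.** *Let $e\in\mathcal H_{\mathcal O}$ be an idempotent, and $g\in\Gamma_c$ an element commuting with $e$. Let $V$ be a $k$-representation of finite length. If $g\in\Gamma_{\ell'}$, then $B_V(ge)$ is the Brauer character of $g$ on $eV$. Otherwise $B_V(ge)=0$.*

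The idempotent $e$ need not be supported on compact elements.

*Proof.* Steps 1–3 treat $g=1$.

**Step 1: partial traces.** Let $Y\subset\Gamma$ be open, closed and invariant. For $h\in\mathcal H_k$, choose a decomposition fine for $\{Y,\Gamma\setminus Y\}$, and put
$$t_N(h,Y)=\sum_{|w|=N,\ S_w\subset Y}\tau_V(h_w)\ \in\ \mathcal O/\ell^{n+1}.$$
The index set is stable under rotation, since $Y$ is invariant.

This sum does not depend on the decomposition. Indeed, for sufficiently small $U$, write $h_\alpha=\sum_\beta a_{\alpha\beta}\,g_\beta e_U$, with distinct cosets $g_\beta U$. Lift the operators $g_\beta e_U$ to matrices $X_\beta$, and take $X_\alpha=\sum_\beta[a_{\alpha\beta}]X_\beta$. Expanding $\sum_{S_w\subset Y}\operatorname{tr}X_w$ gives the corresponding sum for the decomposition of $h$ along the cosets of $U$. Lemma 3.1 then gives the claim.

Let $N'=\ell^{n'}\ge N$. Cutting words of length $N'$ into $N$ equal blocks shows that
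$$t_{N'}(h,Y)\equiv t_N(h^{N'/N},Y)\pmod{\ell^{n+1}}.$$
In particular, $t_{N'}(e,Y)\equiv t_N(e,Y)$.

**Step 2: only $\Gamma_{\ell'}$ contributes.** Let $Y$ be one of the sets in (2.1), containing no $\ell^j$-th power. A word with $S_w\subset Y$ cannot be an $\ell^j$-th power. Thus every rotation orbit contributing to $t_{N'}(e,Y)$ has size divisible by $\ell^{n'-j}$. Taking $n'$ large gives $t_N(e,Y)=0$.

Only finitely many such $Y$ meet $(\operatorname{supp}e)^N$. Hence
$$\dim eV=\tau_V(e^N)\equiv t_N(e,\Gamma_{\ell'})\pmod{\ell^{n+1}}.$$

**Step 3: comparison with $B_V$.** Decompose $e$ over $\mathcal O$. Take the decomposition fine for $\{\Gamma_{\ell'},\Gamma\setminus\Gamma_{\ell'}\}$, and also for the cover by $\Gamma\setminus\Gamma_c$ and the compact open subgroups. Then
$$B_V(e)=B_V(e^N)=\sum_{|w|=N,\ S_w\subset\Gamma_{\ell'}}B_V(h_w).$$
Consider a word $w=v^{\ell^i}$ in this sum, with orbit of size $\ell^{n-i}$. The elements of $S_v$ are compact, so $S_v$ lies in a compact open subgroup $J$. Thus $h_v\in\mathcal O[J/U]$ for an open normal pro-$p$ subgroup $U$.

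By Brauer's theorem [Se, Theorem 33], $V^U$ is the reduction of a virtual $\mathcal O[J/U]$-lattice, with character $\chi$ say. As $h_w$ is supported on $\ell$-regular elements, (3.1) gives
$$B_V(h_w)=\chi(h_v^{\ell^i})\equiv\tau_V(h_w)\pmod{\ell^{i+1}}.$$
Summing over orbits, we get $B_V(e)\equiv t_N(e,\Gamma_{\ell'})\equiv\dim eV$ modulo $\ell^{n+1}$. Since $n$ is arbitrary, $B_V(e)=\dim eV$.

**Step 4: $g=u\ne1$ has $\ell$-power order.** Decompose $e$ along the cosets of a small $U$ normalized by $u$, finely for $u^{-1}\Gamma_{\ell'}$ and its complement. Conjugation by $u$ permutes the pieces, say $uh_\alpha u^{-1}=h_{u\alpha}$. We have
$$B_V(ue)=\sum_{|w|=N}B_V(uh_w).$$
As $B_V$ is a trace, the summand is invariant under
$$s(\alpha_1,\dots,\alpha_N)=(u^{-1}\alpha_N,\alpha_1,\dots,\alpha_{N-1}).$$
The map $s^N$ applies $u^{-1}$ to every letter, so $s$ has $\ell$-power order.

Suppose the orbit of $w$ has size $d\le N/\ell^b$. Then $s^Nw=w$, so all letters of $w$ are fixed by $u$, and $w=v^{N/d}$.

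A coset of $U$ stable under conjugation by $u$ contains an element commuting with $u$. This follows by compactness, since an $\ell$-group acting on a finite set of $p$-power cardinality has a fixed point. Hence $uS_w$ contains an element $u\gamma^{N/d}$ with $\gamma$ commuting with $u$.

If this element is compact, then so is $\gamma$. In that case $\gamma^{N/d}$ is $\ell$-regular, and $u\gamma^{N/d}$ has $\ell$-part $u\ne1$. So in every case $u\gamma^{N/d}\notin\Gamma_{\ell'}$. By fineness, $B_V(uh_w)=0$.

All remaining orbits have size divisible by $\ell^{n-b}$. Letting $n$ grow gives $B_V(ue)=0$.

**Step 5: general $g$.** Write $g=ug'$ in the closure of $\langle g\rangle$, with $u$ of $\ell$-power order and $g'$ $\ell$-regular. Choose $m$ prime to $\ell$ with $g'^me=e$. For $\zeta^m=1$, the elements
$$e_\zeta=\frac1m\sum_{i=0}^{m-1}\zeta^{-i}g'^ie$$
are idempotents of $\mathcal H_{\mathcal O}$ commuting with $u$, and $ge=\sum_\zeta\zeta\,ue_\zeta$. Apply Step 3 if $u=1$, and Step 4 otherwise. ∎

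**Corollary 3.3.** *For $f\in\mathcal H_K^c$ there is a $K$-linear combination $f^M$ of elements $ge$ as in Theorem 3.2 such that*
$$\Theta_\sigma(f^M)=\Theta_{T_M\sigma}(f)\quad(\sigma\in R_K),\qquad B_x(f^M)=B_{T_Mx}(f)\quad(x\in R_k).$$

*Proof.* We may take $f=ge_U$, with $g$ compact and normalizing $U$. Then $g$ permutes the summands of (2.3). On a fixed summand it acts through a compact element $m_x$ in the image of $P\cap xgUx^{-1}$. This element is $\ell$-regular exactly when $g$ is, because $U$ and the compact subgroups of $N_P$ are pro-$p$.

So the ordinary or Brauer character of $i_M\rho$ at $f$ equals that of $\rho$ at $\sum m_xe_{U_x}$, the sum being over the fixed summands.

Choose a point $y$ as in Lemma 2.1 fixed by $m_x$ and $U_x$, and take $U'=G_{y,r}$ small. Then $m_xe_{U_x}$ is an average of elements $me_{U'_M}$ with $m$ fixing $y$. Replace each by $me$, with $e$ from Lemma 2.1, and apply Theorem 3.2. ∎

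## 4. Removing the noncompact terms

We treat both coefficient fields together.

- If $C=k$, we use $\tau$ modulo $\ell^{n+1}$, with values in $\Lambda=\mathcal O/\ell^{n+1}$.
- If $C=K$, then $\tau$ is the ordinary trace, $[a]=a$, and $\Lambda=K$.

The group $\Gamma$ is covered by its compact open subgroups and by the sets $UgU$, with $g$ noncompact and $U$ adapted to $g$. The next lemma is a version of the theorem of [CH] that the elliptic cocentre lies in the rigid cocentre. Its first step adapts the Deligne–Casselman character formula.

**Lemma 4.1.** *Let $\varphi(V)=\sum_ia_i\tau_V(h_i)$, with $a_i\in\Lambda$ and each $h_i\in\mathcal H_C$ supported in a member of this cover. If $\varphi$ vanishes on $I_C$, then the terms attached to the sets $UgU$ sum to zero on $R_C$.*

*Proof.* **Step 1.** Let $h$ be supported in $UgU$. After conjugation, the parabolic $P=MN_P$ attached to $g$ is standard. Put $\nu=H_M(g)$.

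For a finite length representation $\rho$ of $M$, let $\mathcal F(\rho)$ be the space of locally constant $f:PU\to\rho$ with $f(px)=\rho(p)f(x)$. Since $PUg\subset PU$, the semigroup generated by $U$ and $g$ acts by right translation. Put $\psi_h(\rho)=\tau(h\mid\mathcal F(\rho))$. We claim that
$$\tau_V(h)=\psi_h(V_P).\tag{4.1}$$

Choose an adapted normal subgroup $U'$ of $U$ under which $h$ is bi-invariant, and put $T=e_{U'}ge_{U'}$. Consider
$$V^{U'}\longrightarrow\mathcal F(V_P)^{U'}\longrightarrow(V_P)^{U'_M}.$$
The first map sends $v$ to $x\mapsto\overline{xv}$. The second is evaluation at $1$, and it intertwines $T$ with $g$.

The operator $T$ is nilpotent on the kernel of the second map. Indeed, for $u\in U^-$ and large $j$,
$$f(ug^j)=g^jf(g^{-j}ug^j)=g^jf(1).$$
By (2.2), the first map therefore becomes bijective after inverting $T$. So $T$ is nilpotent on its kernel and cokernel. The same holds for $h$, since $h^j$ is a combination of elements $uT^ju'$ with $u,u'\in U$. This proves (4.1).

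Put $J=\langle g\rangle U_M$, and let $\deg:J\to\mathbb Z$ send $gU_M$ to $1$. We have $\mathcal F(\rho)=C^\infty(U^-,\rho)$ and $UgU=U^+gU_MU^-$. So the action of $h$ involves only the operators $\rho(gm)$ with $m\in U_M$. Hence $\psi_h(\rho)$ depends only on $\rho|_J$, and twisting $\rho|_J$ by $a^{\deg}$ multiplies it by $[a]$.

**Step 2.** Let $Q$ be a standard parabolic with Levi $L$, and $\sigma$ a finite length representation of $L$. For $\chi\in\operatorname{Hom}(\mathfrak a_L,C^\times)$, put $\sigma_\chi=\sigma\otimes(\chi\circ H_L)$. Extend $H_L$ to $Q$, and let $\mathrm{pr}_L$ be the orthogonal projection onto $\mathfrak a_L$ for a $W$-invariant inner product.

By the geometric lemma, $(i_L\sigma_\chi)_P$ has a filtration with pieces $\rho_{w,\chi}$ indexed by $w\in W_M\backslash W/W_L$. The piece $\rho_{w,\chi}$ is induced from $P_w=M\cap wQw^{-1}$. It depends on $\chi$ through the twist of the inducing representation by $m\mapsto\chi(H_L(w^{-1}mw))$.

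Suppose $m\in P_w$ is $M$-conjugate to $j\in J$. A power of $m$ is the product of an element of $A_M$ and a compact element. Therefore
$$H_L(w^{-1}mw)=\deg(j)\,\mathrm{pr}_L(w^{-1}\nu).$$
By Mackey's formula, $\rho_{w,\chi}|_J$ is thus the twist of $\rho_{w,1}|_J$ by $\chi(\mathrm{pr}_Lw^{-1}\nu)^{\deg}$. Consequently
$$\tau_{i_L\sigma_\chi}(h)=\sum_w[\chi(\mathrm{pr}_Lw^{-1}\nu)]\,\psi_h(\rho_{w,1}).\tag{4.2}$$

**Step 3.** Group the noncompact terms of $\varphi$ according to $\nu$. By (4.1), their sum is $\sum_\nu\psi_\nu(V_{P_\nu})$, where $\psi_\nu$ is a combination of forms $\psi_h$.

Suppose some $\psi_\nu$ is nonzero, and choose such a $\nu$ of maximal length. Take $Q=P_\nu$, and expand the identity $\varphi(i_L\sigma_\chi)=0$ using (4.2).

The functions $\chi\mapsto[\chi(v)]$, for $v\in\mathfrak a_L$, are linearly independent over $\Lambda$, by Dedekind's lemma over $C$. The compact terms are independent of $\chi$.

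A term of a nonzero $\psi_{\nu'}$ contributes to the coefficient of $[\chi(\nu)]$ only if $\mathrm{pr}_Lw^{-1}\nu'=\nu$. Maximality forces $w^{-1}\nu'=\nu$. Dominance then gives $\nu'=\nu$ and $w\in W_L$. So this coefficient is $\psi_\nu(\delta_Q^{1/2}\sigma)$. It vanishes for all $\sigma$, a contradiction. ∎

**Corollary 4.2.**

(a) *Suppose $\mathcal A$ kills $I_k$. If $x\in R_k\otimes K$ and $B_x=0$, then $\mathcal Ax=0$.*

(b) *We have $c\mathcal AR_K\subset R_K^{\rm int}$.*

*Proof.* (a) By §2.1, we may assume $x\in R_k$. Fix $h\in\mathcal H_k$ and put $\varphi(V)=\tau_{c\mathcal AV}(h)$. This form vanishes on $I_k$. By Lemma 2.2, it is a $\mathbb Z$-linear combination of forms $\tau_V(h')$, with $h'$ a matrix over $\mathcal H_k$.

Let $\mathrm{Fr}$ be the Frobenius automorphism of $\mathcal O$. Then $\mathrm{Fr}^n\tau_V(h')=\tau_V(h'^{\ell^n})$. Decompose $h'$ into terms $a_\alpha\otimes g_\alpha e_U$, with $a_\alpha$ a matrix over $k$ and $U$ small. Since $\tau$ is multiplicative on tensor products, Lemma 3.1 shows that $\mathrm{Fr}^n\varphi$ modulo $\ell^{n+1}$ has the form required in Lemma 4.1.

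Hence it equals the sum of its compact terms. These vanish at $x$, because $B_x=0$. As $n$ is arbitrary, $\tau_{c\mathcal Ax}(h)=0$ for every $h$.

If $c\mathcal Ax\neq0$, write it as $\ell^jx'$ with $x'\notin\ell R_k$. Then the $k$-valued trace of $x'$ vanishes identically. This contradicts the linear independence of the traces of irreducible representations.

(b) Let $f\in\mathcal H_{\overline{\mathbb Z}_\ell}$. Summing diagonal entries in Lemma 2.2 gives $f'\in\mathcal H_{\overline{\mathbb Z}_\ell}$ with $\Theta_{c\mathcal A\sigma}(f)=\Theta_\sigma(f')$ for all $\sigma$. By Lemma 4.1, this equals $\Theta_\sigma(1_{\Gamma_c}f')$. It lies in $\overline{\mathbb Z}_\ell$, since compact elements have roots of unity as eigenvalues.

Write $c\mathcal A\sigma=\sum n_i\sigma_i$, with $n_i\neq0$ and distinct irreducible $\sigma_i$. Realize the $\sigma_i$ over a finite extension $E/\mathbb Q_\ell$.

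For every $U$, the image of $e_U\mathcal H_{\mathcal O_E}e_U$ spans $\bigoplus\operatorname{End}_E(\sigma_i^U)$. This image pairs integrally with itself under the nondegenerate form $\sum n_i\operatorname{tr}(X_iY_i)$. So it lies in the dual of a lattice, and is finitely generated over $\mathcal O_E$. Hence each nonzero vector of $\sigma_i$ generates an admissible lattice. ∎

## 5. Proof of Theorem A

### 5.1. The Euler–Poincaré pairing

On $R_K$, put $\mathrm{EP}(\sigma,\rho)=\sum_i(-1)^i\dim\operatorname{Ext}^i_\Gamma(\sigma,\rho)$. We recall three facts.

**(E1)** (Schneider–Stuhler [SS, II.3, III.4].) The pairing vanishes if either argument lies in $I_K$. For a facet $\mathfrak f$ of the reduced building, let $\Gamma_{\mathfrak f}$ be its compact stabilizer and $\varepsilon_{\mathfrak f}$ its orientation character. Let $U_{\mathfrak f}$ be the normal pro-$p$ subgroup defined in [SS] at a given level. If the level is large enough for $\sigma$, then for all $\rho$,
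$$\mathrm{EP}(\sigma,\rho)=\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}\langle\varepsilon_{\mathfrak f}\sigma^{U_{\mathfrak f}},\rho^{U_{\mathfrak f}}\rangle.\tag{5.1}$$
The sum is over the finitely many orbits of facets, and the brackets are the character pairings of the finite groups $\Gamma_{\mathfrak f}/U_{\mathfrak f}$.

**(E2)** By the Langlands classification, $R_K$ is generated by $I_K$ and the tempered representations. The latter span a direct sum $\bigoplus L_\delta$, over conjugacy classes of discrete series $\delta$ of Levi subgroups $M$. Here $L_\delta$ is spanned by the constituents of $i_M\delta$. It is identified with the lattice of virtual projective characters, for a fixed cocycle, of the R-group of $\delta$.

The $L_\delta$ are orthogonal for $\mathrm{EP}$. On $L_\delta$ we have
$$\mathrm{EP}(\sigma,\rho)=\langle D\sigma,\rho\rangle,$$
where the irreducibles are orthonormal and $D$ is multiplication by $d(r)=\det(1-r\mid\mathfrak a_M)$. This is Arthur's formula, proved in every characteristic by Opdam–Solleveld [OS]. They compute all the groups $\operatorname{Ext}^i_G$, and one passes to $\Gamma$ by $\operatorname{Ext}^*_G\simeq\operatorname{Ext}^*_\Gamma\otimes H^*(Z,K)$.

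**(E3)** The kernel of $D$ lies in $I_K\otimes K$ ([Ar, §2]; see [KSV, §4] for positive characteristic).

Let $\Phi(X)=\prod(X-d)$, where $d$ runs over the distinct nonzero values of $\det(1-w\mid\mathfrak a_M)$, for standard $M$ and $w\in W$ normalizing $M$. Each $d$ is a product of values at $1$ of cyclotomic polynomials of index greater than $1$ and dividing $|W|$. So $d_0=|\Phi(0)|$ divides a power of $|W|$.

**Lemma 5.1.** *The pairing $\mathrm{EP}$ is nondegenerate on $\mathcal E=\mathcal A(R_K\otimes K)$. If a linear form $\psi:R_K\to\mathbb Z$ vanishes on $I_K$ and on all but finitely many Bernstein components, then $d_0\psi=\mathrm{EP}(t,\cdot)$ for some $t\in R_K$.*

*Proof.* By (E1)–(E3), the radical of $\mathrm{EP}$ is $I_K\otimes K$. This gives the first claim.

On $L_\delta$, write $\psi=\langle s_\delta,\cdot\rangle$ with $s_\delta\in L_\delta$. By (Q3), only finitely many $s_\delta$ are nonzero. The operator $D$ is self-adjoint. It preserves $L_\delta$, because $d$ is the character of $\sum(-1)^i\wedge^i\mathfrak a_M$.

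By (E3), $s_\delta$ is orthogonal to $\ker D$. Hence $\Phi(D)s_\delta=0$, so $d_0s_\delta=Dt_\delta$ with $t_\delta\in L_\delta$. Take $t=\sum t_\delta$. ∎

### 5.2. Lifting with coefficients in K

We prove Theorem A by induction on the semisimple $F$-rank. Assume it for all proper Levi subgroups of $G$.

Then a nonzero multiple of every properly induced $k$-representation is the reduction of a properly induced virtual $K$-representation. By (Q1) and (Q3), $\mathcal A$ kills $I_k$. Thus $\mathcal A$ is a projector on $R_k\otimes K$, and Corollary 4.2(a) applies. By Corollary 4.2(b), $r_\ell$ extends $K$-linearly to $\mathcal E$.

**Proposition 5.2.** *Let $x\in\mathcal A(R_k\otimes K)$. There is $\beta(x)\in\mathcal E$ with $\Theta_{\beta(x)}=B_x$ on $\mathcal H_K^c$. It satisfies $r_\ell\beta(x)=x$.*

*Proof.* Choose an idempotent $z$ as in (Q2) for the constituents of $x$. The space $\mathcal E_z=\mathcal A(zR_K\otimes K)$ is finite-dimensional by (Q3).

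For $f\in\mathcal H_K^c$, take $f^M$ from Corollary 3.3 and put
$$f^\sharp=z\Bigl(f+\sum c_Mf^M\Bigr).$$
Then $\Theta_\sigma(f^\sharp)=\Theta_{\mathcal Az\sigma}(f)$ for all $\sigma\in R_K$.

If $g$ and $e$ are as in Theorem 3.2, so are $g$ and $ze$. That theorem gives $B_x(gze)=B_x(ge)$. Hence
$$B_x(f^\sharp)=B_{\mathcal Ax}(f)=B_x(f).$$

Suppose all characters in $\mathcal E_z$ vanish at $f$. By (Q4), $f^\sharp$ is a sum of commutators, so $B_x(f)=0$. Since $\mathcal E_z$ is finite-dimensional, $B_x$ agrees on $\mathcal H_K^c$ with the character of some $\beta(x)\in\mathcal E_z$.

Finally, $r_\ell\beta(x)-x$ is fixed by $\mathcal A$ and has zero Brauer character. It vanishes by Corollary 4.2(a). ∎

### 5.3. Controlling the denominators

For $\rho\in\mathcal E$, put $\rho^\circ=\beta(r_\ell\rho)$. Then $r_\ell\rho^\circ=r_\ell\rho$. On compact elements, the character of $\rho^\circ$ is $1_{\Gamma_{\ell'}}\Theta_\rho$. So (5.1) gives
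$$\mathrm{EP}(\sigma^\circ,\rho)=\mathrm{EP}(\sigma,\rho^\circ)\qquad(\sigma,\rho\in\mathcal E).\tag{5.2}$$

Let $\pi\in R_k$, and put $x=c\mathcal A\pi\in R_k$. Fix a level at which (5.1) holds for $\sigma=\beta(x)$. By Brauer's theorem, each $x^{U_{\mathfrak f}}$ lifts to a virtual character $\xi_{\mathfrak f}$ of $\Gamma_{\mathfrak f}/U_{\mathfrak f}$. Define
$$\Xi(\rho)=\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}\langle\varepsilon_{\mathfrak f}\xi_{\mathfrak f},\rho^{U_{\mathfrak f}}\rangle .$$

Lemma 5.1 applies to the integer-valued form $\psi=\Xi\circ c\mathcal A$, and gives $t\in R_K$. Put $y=\mathcal At/(cd_0)$. Then $\mathrm{EP}(y,\rho)=\Xi(\rho)$ for all $\rho\in\mathcal E$.

The character of $\beta(x)^{U_{\mathfrak f}}$ equals $\xi_{\mathfrak f}$ on $\ell$-regular elements and is zero elsewhere. Therefore, for $\rho\in\mathcal E$,
$$\mathrm{EP}(y^\circ,\rho)=\mathrm{EP}(y,\rho^\circ)=\Xi(\rho^\circ)=\mathrm{EP}(\beta(x),\rho).$$
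By nondegeneracy $y^\circ=\beta(x)$, and so $r_\ell y=x$.

Now $c^2d_0y=c\mathcal At$ lies in $R_K^{\rm int}$ by Corollary 4.2(b). Also $c\pi-x\in I_k$. Hence
$$c^3d_0\,\pi\in\operatorname{im}r_\ell+I_k .$$
Let $n'$ be the least common multiple of the integers supplied by induction for the proper Levi subgroups, with $n'=1$ if there are none. Then $c^3d_0n'\pi$ lies in $r_\ell R_K^{\rm int}(G)$.

Unramified characters lift by the Teichmüller map, so the same holds for every irreducible $k$-representation of $G$. This proves Theorem A with $n=c^3d_0n'$. ∎

## 6. Proof of Theorem B

This section is independent of §§3–5. Assume the hypotheses of Theorem B. Then $F$ contains the $\ell$-th roots of unity, and $-1$ is an $\ell$-th power.

Put $S=\mathrm{SL}_\ell(F)$ and $\Delta=F^\times/F^{\times\ell}$, a group of order $\ell^2$. Since $\Delta=\mathrm{GL}_\ell(F)/F^\times S$, it acts on isomorphism classes of representations of $S$. We write this action as $V\mapsto V^a$.

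Let $I^+\subset\mathrm{SL}_\ell(\mathcal O_F)$ be the preimage of the upper unitriangular group over $\mathbb F_q$. Let $\chi$ be the inflation to $I^+$ of a nondegenerate character. Put
$$w(V)=\sum_{a\in\Delta}\dim\operatorname{Hom}_{I^+}(\chi,V^a).$$
As $I^+$ is pro-$p$, the function $w$ is additive and is preserved by reduction modulo $\ell$.

**Lemma 6.1.** *An irreducible $K$-representation $\pi$ of $S$ with trivial central character is fixed by a nontrivial element of $\Delta$.*

*Proof.* Suppose its stabilizer is trivial. Choose an irreducible representation $\tilde\pi$ of $\mathrm{GL}_\ell(F)$ containing $\pi$. By Clifford theory, $\tilde\pi$ is induced from $F^\times S$. So it is fixed by twisting by every character $\eta$ of $\Delta$.

The same holds for its semisimple Langlands parameter $\phi$. Taking $\eta$ unramified shows that $\phi=\operatorname{Ind}_{E/F}\theta$, where $E/F$ is unramified of degree $\ell$ and $\theta$ is a character of $E^\times$. Taking $\eta$ ramified gives
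$$\theta\circ s=\theta\cdot(\eta\circ N_{E/F})$$
for some $s\in\operatorname{Gal}(E/F)$. Here $s\ne1$, since $\eta\circ N_{E/F}\neq1$.

Choose a unit $u\in F^\times$ that is not an $\ell$-th power, and $v\in E$ with $v^\ell=u$. Then $\zeta=s(v)/v$ is an $\ell$-th root of unity, and
$$\theta(\zeta)=\eta(N_{E/F}v)=\eta\bigl((-1)^{\ell-1}u\bigr)=\eta(u)\ne1.$$
The central character of $\tilde\pi$ is $\det\phi$, which agrees with $\theta$ on $\mathcal O_F^\times$. So the central element $\zeta\in S$ acts nontrivially on $\pi$, a contradiction. ∎

**Lemma 6.2.** *There is a $k$-representation $V_0$ of $S$ of finite length, trivial on the centre, with $w(V_0)=1$.*

*Proof.* Let $\eta_0$ be a character of $\mathbb F_q^\times$ of order $\ell$. The character $\eta_0\circ N$ of $\mathbb F_{q^\ell}^\times$ is trivial on $\mathbb F_q^\times$, so it equals $\theta_0^{q-1}$ for some $\theta_0$.

The character $\theta_0$ is regular. It defines a cuspidal representation $\sigma$ of $\mathrm{GL}_\ell(\mathbb F_q)$ with $\sigma\otimes(\eta_0\circ\det)\simeq\sigma$. Let $\tilde\pi$ be the compact induction of $\sigma$ from $\varpi^{\mathbb Z}\mathrm{GL}_\ell(\mathcal O_F)$, with $\varpi$ acting trivially. It is irreducible and integral, and it is fixed by all $\ell^2$ characters of $\Delta$. Hence $\dim\operatorname{End}_S(\tilde\pi)=\ell^2$.

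Let $K_1$ be the first congruence subgroup of $\mathrm{GL}_\ell(\mathcal O_F)$. We have $\tilde\pi^{K_1}=\sigma$. Since $p\neq\ell$, we also have $K_1=(1+\varpi\mathcal O_F)(K_1\cap S)$, so $\tilde\pi^{K_1\cap S}=\sigma$. The existence and uniqueness of the Whittaker model of $\sigma$ give
$$\dim\operatorname{Hom}_{I^+}(\chi,\tilde\pi)=1 .$$

All constituents of $\tilde\pi|_S$ have the same multiplicity, which must therefore be $1$. So $\tilde\pi|_S=\bigoplus_{a\in\Delta}\pi^a$ with $\pi$ irreducible, and $w(\pi)=1$.

Let $V_0$ be the reduction of a lattice in $\pi$. The centre acts on $\pi$ by $\ell$-th roots of unity, hence trivially on $V_0$. ∎

**The group.** Put $m=\ell+1$. Choose pairwise non-proportional nonzero linear forms $\lambda_1,\dots,\lambda_m$ on $\mathbb F_\ell^2$, and consider the Hamming code
$$\mathcal C=\Bigl\{(c_i)\in\mathbb F_\ell^m:\sum c_i\lambda_i=0\Bigr\}.$$
It has two properties.

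1. No element of $\mathcal C$ has exactly one nonzero coordinate.
2. Every element of $\mathcal C^\perp$ has a zero coordinate. Indeed, such an element is $(\lambda_i(v))_i$ for some $v$, and the lines $\ker\lambda_i$ cover $\mathbb F_\ell^2$.

Let $\mu=\mathcal C\otimes\mu_\ell\subset\mu_\ell^m$ and $G=(\mathrm{SL}_\ell^m/\mu)(F)$. By Galois cohomology, $H=S^m/\mu(F)$ is an open normal subgroup of $G$, with
$$G/H=H^1(F,\mu)=\mathcal C\otimes\Delta\subset\Delta^m .$$
The action of $G/H$ on representations of $S^m$ is the restriction of the action of $\Delta^m$.

**The obstruction.** For a representation $\Pi$ of $G$ of finite length, over $K$ or $k$, we can therefore define
$$\Omega(\Pi)=\sum_{a\in\Delta^m/(\mathcal C\otimes\Delta)}\dim\operatorname{Hom}_{(I^+)^m}\bigl(\chi^{\otimes m},(\Pi|_{S^m})^a\bigr).$$
This function is additive, and $\Omega\circ r_\ell=\Omega$.

Let $\Pi$ be irreducible over $K$. Its restriction to $S^m$ is a direct sum of $\Delta^m$-conjugates of an irreducible representation $\pi_1\otimes\dots\otimes\pi_m$. The central character is trivial on $\mu(F)$, so it corresponds to an element of $\mathcal C^\perp$.

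By property 2, some $\pi_i$ has trivial central character. By Lemma 6.1, $\Pi|_{S^m}$ is then fixed by a nontrivial element of the $i$-th factor of $\Delta^m$. By property 1, this element has order $\ell$ in $\Delta^m/(\mathcal C\otimes\Delta)$. The summands of $\Omega(\Pi)$ are constant on its orbits, so $\ell$ divides $\Omega(\Pi)$.

On the other hand, $V_0^{\otimes m}$ is a representation of $H$. The restriction of $\operatorname{Ind}_H^GV_0^{\otimes m}$ to $H$ is the sum of the conjugates of $V_0^{\otimes m}$ under $\mathcal C\otimes\Delta$. Hence
$$\Omega\bigl(\operatorname{Ind}_H^GV_0^{\otimes m}\bigr)=w(V_0)^m=1 .$$
Thus $\Omega$ induces a surjection $\operatorname{coker}r_\ell\to\mathbb Z/\ell$. This proves Theorem B. ∎

For the product $G^j$, the form $\Omega^{\otimes j}$ gives a surjection onto $\mathbb Z/\ell^j$. So the integer in Theorem A cannot be chosen independently of the root system.

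## References

- [Ar] J. Arthur, *On elliptic tempered characters*, Acta Math. 171 (1993).
- [Ba] H. Bass, *Euler characteristics and characters of discrete groups*, Invent. Math. 35 (1976).
- [BDK] J. Bernstein, P. Deligne, D. Kazhdan, *Trace Paley–Wiener theorem for reductive p-adic groups*, J. Analyse Math. 47 (1986).
- [CH] D. Ciubotaru, X. He, *Cocenters of p-adic groups, III: Elliptic and rigid cocenters*, arXiv:1703.00378.
- [Da1] J.-F. Dat, *Finitude pour les représentations lisses de groupes p-adiques*, J. Inst. Math. Jussieu 8 (2009).
- [Da2] J.-F. Dat, *Un cas simple de correspondance de Jacquet-Langlands modulo ℓ*, with an appendix by M.-F. Vignéras, Proc. London Math. Soc. 104 (2012).
- [De] P. Deligne, *Le support du caractère d'une représentation supercuspidale*, C. R. Acad. Sci. Paris 283 (1976).
- [DHKM1] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Finiteness for Hecke algebras of p-adic groups*, arXiv:2203.04929.
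- [DHKM2] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Local Langlands in families: the banal case*, arXiv:2406.09283.
- [Dr] J. Droschl, *Lifting banal representations of classical groups*, arXiv:2604.07516.
- [He] X. He, *Modular representations of reductive p-adic groups and the kernel of the trace map*, arXiv:2611.16847.
- [HL] G. Henniart, B. Lemaire, *La transformée de Fourier pour les espaces tordus sur un groupe réductif p-adique*, in Astérisque 386 (2017).
- [HV] G. Henniart, M.-F. Vignéras, *Representations of SL₂(F)*, arXiv:2404.11188.
- [Ka] D. Kazhdan, *Cuspidal geometry of p-adic groups*, J. Analyse Math. 47 (1986).
- [KSV] D. Kazhdan, M. Solleveld, Y. Varshavsky, *Rationality properties of complex representations of reductive p-adic groups*, arXiv:2510.24201.
- [MS1] A. Mínguez, V. Sécherre, *Représentations lisses modulo ℓ de GLₘ(D)*, Duke Math. J. 163 (2014).
- [MS2] A. Mínguez, V. Sécherre, *Correspondance de Jacquet-Langlands locale et congruences modulo ℓ*, Invent. Math. 208 (2017).
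- [OS] E. Opdam, M. Solleveld, *Extensions of tempered representations*, Geom. Funct. Anal. 23 (2013).
- [Se] J.-P. Serre, *Linear Representations of Finite Groups*, Springer, 1977.
- [SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).
- [Ts] C.-C. Tsai, *Local characters of mod-ℓ representations of a p-adic reductive group*, arXiv:2510.20509.
- [Vi] M.-F. Vignéras, *Représentations ℓ-modulaires d'un groupe réductif p-adique avec ℓ ≠ p*, Birkhäuser, 1996.
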